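\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}\def\P{\mathbb P}
\def\m{\mathfrak m}\def\HH{\mathbf H}
\newcommand{\ov}{\overline}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title{Direct summands of Jacobians over finite and finitely generated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, after inverting $p$, every abelian variety over a finite field of characteristic $p$ is a direct summand of the Jacobian of a curve with a rational point. It is not necessary to invert $p$ if it exceeds twice the dimension. In particular, the integral Tate conjecture for $1$-cycles holds for all abelian varieties over finite fields at every prime $\ell\neq p$, including $\ell=2$. Over every infinite finitely generated field, we show that it fails at each prime invertible in the field.
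\end{abstract}

\maketitle

\section{Introduction}

Every abelian variety $X$ over a field $k$ is an isogeny factor of a Jacobian. When is the isogeny unnecessary? For $k=\mathbb C$, Beckmann--de Gaay Fortman \cite{BdGF} and Voisin \cite{Voisin} turned this into a question about $1$-cycles, and Scavia--Suzuki \cite{SS} did so over any field.

Let $S$ be a set of primes. We call $X$ a \emph{prime-to-$S$ direct summand} of $Y$ if the multiplication map $n_X$ factors through $Y$ for some $n\neq0$ with no prime factor in $S$. Let $g=\dim X$ and $p=\operatorname{char}k$. The \emph{integral Tate conjecture for $1$-cycles at $\ell\neq p$} asserts that the cycle map
\[CH_1(X)\otimes\Z_\ell\to H^{2g-2}(X_{\ov k},\Z_\ell(g-1))^{\operatorname{Aut}(\ov k/k)}\]
is surjective. For $k$ finite and $\ell=p$, the target is $H^{2g-2}(X/W(k))^{F=p^{g-1}}$.

\begin{thm}[{Scavia--Suzuki \cite[Theorems 1.2, 5.2, 5.3]{SS}}]\label{thm:SS}
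Let $\mathcal P$ be the Poincar\'e bundle of $X$, and consider the following statements.
\begin{enumerate}
\item $X$ is a prime-to-$S$ direct summand of a product of Jacobians of curves with a $k$-point.
\item The cohomology class of $\operatorname{ch}(\mathcal P)$ is algebraic at each $\ell\in S$. If $k$ is finite, a prime-to-$S$ multiple of $\operatorname{ch}(\mathcal P)$ lifts to $CH^*(X\times\widehat X)$.
\item The cohomology class of $\theta^{g-1}/(g-1)!$ is algebraic at each $\ell\in S$. Here $\theta\in\operatorname{NS}(X_{\ov k})$ is Galois-invariant and $\deg(\theta^g/g!)$ is prime to $S$.
\item The integral Tate conjecture for $1$-cycles holds for $X$ at each $\ell\in S$.
\end{enumerate}
Then (1) is equivalent to (2), and to (3) if such a $\theta$ exists. If $k$ is finite, or finitely generated with $p\notin S$, then (1) implies (4), and the converse holds if $\theta$ exists.
\end{thm}

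Whether these statements hold over finite fields is left open in \cite{SS}. Schoen \cite{Schoen} deduced the integral Tate conjecture for $1$-cycles over $\ov\F_p$, at all $\ell\neq p$, from the Tate conjecture for surfaces. Under the same assumption, Scavia--Suzuki \cite{SS2} treated liftable varieties over the finite field itself, for odd $p$ and almost all $\ell$.

Over other fields the statements can fail. Petrov--Skorobogatov \cite{PS} and Scavia--Suzuki \cite{SS} gave examples over global fields, at $\ell=2$. For very general complex abelian varieties, failure is due to Engel--de Gaay Fortman--Schreieder \cite{EdGFS} at $\ell=2$ and to Engel--Schreieder \cite{ES} at odd primes; see also Milne \cite{Milne}.

\subsection{Main results}
Over finite fields, we prove the statements of Theorem \ref{thm:SS} away from $p$. We assume neither the existence of $\theta$ nor any conjecture.

\begin{thm}\label{thm:main}
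Let $X$ be an abelian variety of dimension $g\geq1$ over a finite field $k$ of characteristic $p$.
\begin{enumerate}
\item[(a)] Let $p^e$ be the largest power of $p$ dividing $(2g-1)!$. Then $(p^e)_X$ factors through the Jacobian of a curve with a $k$-point. In particular, the integral Tate conjecture for $1$-cycles holds for $X$ at every $\ell\neq p$, and $\operatorname{ch}(\mathcal P)$ lifts to $CH^*(X\times\widehat X)[1/p]$.
\item[(b)] Assume one of the following:
\begin{enumerate}
\item[(i)] $p>2g$;
\item[(ii)] $p\geq g$, and $\deg(\theta^g/g!)$ is prime to $p$ for some Galois-invariant $\theta\in\operatorname{NS}(X_{\ov k})$;
\item[(iii)] $X$ has an endomorphism whose characteristic polynomial modulo $p$ has no root of multiplicity $\geq p$.
\end{enumerate}
Then $X$ is a direct summand of the Jacobian of a curve with a $k$-point. Thus (1), (2) and (4) of Theorem \ref{thm:SS} hold for the set of all primes.
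\end{enumerate}
\end{thm}

Outside the cases in (b), we do not know whether $p^e$ can be replaced by $1$. This is all that remains of the question over finite fields. Away from the characteristic, we obtain a complete answer over finitely generated fields.

\begin{thm}\label{thm:fg}
Let $k$ be a finitely generated field and $\ell$ a prime invertible in $k$. The following are equivalent:
\begin{enumerate}
\item $k$ is finite;
\item every abelian variety over $k$ is a prime-to-$\ell$ direct summand of a product of Jacobians;
\item every abelian variety over $k$ satisfies the integral Tate conjecture for $1$-cycles at $\ell$.
\end{enumerate}
If $k$ is infinite, (2) and (3) fail for a principally polarized abelian variety which is geometrically a power of an elliptic curve.
\end{thm}

Finally, over any field, one curve suffices in Theorem \ref{thm:SS}(1).

\begin{thm}\label{thm:one}
Let $X$ be an abelian variety over a field $k$, and let $n\neq0$. If $n_X$ factors through a product of Jacobians of curves with a $k$-point, then it factors through the Jacobian of a single curve with a $k$-point.
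\end{thm}

\subsection{Strategy and structure of the paper}
We map a curve $C$ to $X\times X$ and pull it back along multiplication by $\ell^n$ on the second factor. This gives a cover $D\to C$ with group $G=X[\ell^n]$. Subtracting the second coordinates defines a morphism $(D\times D)/G\to X$, whose source satisfies the Tate conjecture. We then move $C$ in a linear system until this surface acquires a suitable Tate class. The idea of creating Tate classes by monodromy and Chebotarev's theorem is Schoen's \cite{Schoen}.

We may only extend $k$ in degree prime to $\ell$, so we need integral information on the monodromy group. Section \ref{sec:quadratic} develops the algebra. It uses a version of Wall's self-intersection form \cite[\S5]{Wall}, which for $\ell=2$ is finer than the intersection form, and arguments modelled on Janssen's theory of vanishing lattices \cite{Janssen}. Section \ref{sec:monodromy} constructs the linear system. Section \ref{sec:lifts} finds the required element of the arithmetic monodromy group; it was suggested by the homological classification of surface group quotients of Dunfield--Thurston \cite{DT}. Theorems \ref{thm:one}, \ref{thm:main} and \ref{thm:fg} are proved in Sections \ref{sec:one}, \ref{sec:main} and \ref{sec:fg}.

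\subsection{Notation}
A Jacobian is that of a smooth projective geometrically integral curve. For a smooth projective $k$-variety $W$ of dimension $d$, we write $H_i(W)=H^{2d-i}(W_{\ov k},\Z_\ell(d))$. We fix a generator of $\Z_\ell(1)$, so that twists only affect Galois actions. Homology of profinite groups is continuous, with coefficients in $\Z_\ell$ unless specified.

For $k=\F_q$, we write $F$ for the Frobenius and put $\HH(W)=H^{2d-2}(W,\Z_\ell(d-1))$. This group is the Pontryagin dual of $H^3(W,\Q_\ell/\Z_\ell(1))$, and it maps onto $H_2(W)(-1)^F$ with finite kernel.

\section{Preliminaries on quadratic modules}\label{sec:quadratic}

Let $G$ be a finite abelian $\ell$-group. The ring $R=\Z_\ell[G]$ is local, with augmentation ideal $I$, maximal ideal $\m=(\ell,I)$ and involution $\ov g=g^{-1}$. Let $\Lambda\subset R$ be the $\Z_\ell$-span of the elements $r\ov r$. It is also spanned by $1$ and the elements $g+g^{-1}$.

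\subsection{Eichler transformations}
A \emph{quadratic module} is a finitely generated $R$-module $H$, free over $\Z_\ell$, with a form $\pair{\ }{\ }\colon H\times H\to R$ and a map $\mu\colon H\to R/\Lambda$. The form is $R$-linear in the first variable, and
\begin{gather*}
\pair ba=-\ov{\pair ab},\qquad \pair aa=\mu(a)-\ov{\mu(a)},\\
\mu(a+b)=\mu(a)+\mu(b)+\pair ab,\qquad \mu(ra)=r\ov r\mu(a).
\end{gather*}
Isometries are $R$-linear and preserve both the form and $\mu$. A vector is \emph{isotropic} if $\mu$ vanishes on it. A submodule or tuple is \emph{totally isotropic} if $\mu$ and the form vanish on it. A \emph{hyperbolic plane} is a submodule $Re\oplus Rf$ with $e,f$ isotropic and $\pair fe=1$. The \emph{reduced rank} of a submodule $V$ is the rank of the alternating $\F_\ell$-valued form on $V/\m V$.

Let $a$ be isotropic, let $\pair va=0$, and let $c\in R$ lift $\mu(v)$. Then
\[\rho(a,v,c)\colon h\mapsto h+\pair hav+\pair hva+\pair haca\]
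is an isometry. Put $t_a=\rho(a,0,1)$. Direct computation gives
\begin{equation}\label{eq:e1}
\begin{split}
\rho(a,v,c)\rho(a,v',c')&=\rho(a,v+v',c+c'+\pair{v'}v),\\
\rho(ra,v,c)&=\rho(a,\ov rv,r\ov rc).
\end{split}
\end{equation}
If $(a,b)$ is totally isotropic and orthogonal to $v$, then $\rho(a,b,0)=\rho(b,a,0)$ and
\begin{equation}\label{eq:e2}
\rho(a+b,v,c)=\rho(a,v,c)\rho(b,v,c)\rho(a,cb,0),\qquad t_{a+b}=t_at_b\,\rho(a,b,0).
\end{equation}

\begin{lem}\label{lem:planes}
A submodule of reduced rank $\geq2m$ contains $m$ mutually orthogonal hyperbolic planes.
\end{lem}
\begin{proof}
A hyperbolic plane splits off orthogonally, so we may take $m=1$. Choose $a,b$ with $\pair ba=1$, and lift $\mu(a),\mu(b)$ to $m_a,m_b\in I$. The equation $c=-m_a-c\ov cm_b$ can be solved in $I$ by iteration, and then $e=a+cb$ is isotropic. Rescale $b$ so that $\pair be=1$, and add a multiple of $e$ to make it isotropic.
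\end{proof}

For the rest of this subsection, $V\subset H$ is a submodule containing $IH$, and $\Gamma$ is a closed group of isometries of $H$ preserving $V$. We assume the following.
\begin{enumerate}
\item[(M1)] $V$ is generated by a set $\Delta$ of isotropic vectors. The $t_\delta$, for $\delta\in\Delta$, topologically generate $\Gamma$, and the submodules $R\delta$ form one $\Gamma$-orbit.
\item[(M2)] There is a totally isotropic pair $e_1,e_2\in V$ such that $t_a\in\Gamma$ for all $a\in Re_1+Re_2$, and $v\mapsto(\pair v{e_1},\pair v{e_2})$ maps $V$ onto $R^2$.
\end{enumerate}
For isotropic $a\in V$, let $\mathcal U(a)$ be the group of all $\rho(a,v,c)$ with $v\in V\cap a^\perp$. It depends only on $Ra$.

\begin{prop}\label{prop:eichler}
Let $a\in V$ be isotropic. Suppose that $\pair Va=R$, or that $a$ is orthogonal to two mutually orthogonal hyperbolic planes in $V$. Then $\mathcal U(a)\subset\Gamma$.
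\end{prop}
\begin{proof}
Let $\mathcal T$ be the set of isotropic $b\in V$ with $t_b\in\Gamma$. It is $\Gamma$-stable. After changing the basis of $Re_1+Re_2$, there are $f_1,f_2\in\Delta$ with $\pair{f_i}{e_j}=\delta_{ij}$. Let $\mathcal T_i$ be the set of $b\in\mathcal T$ such that $\pair b{e_i}$ is a unit.

\emph{Step 1: $\mathcal T_i$ generates $V$.} Let $V_i$ be its span, and let $\delta\in\Delta$. Suppose that $\pair b\delta$ is a unit for some $b\in\mathcal T_i$. Then either $\delta$ or $t_\delta(b)=b+\pair b\delta\delta$ lies in $\mathcal T_i$, so $\delta\in V_i$. If there is no such $b$, then $\pair{V_i}\delta\subset\m$. In both cases $t_\delta$ preserves $V_i+\m V$. This module contains $f_i$, so by (M1) it equals $V$. Now apply Nakayama's lemma.

\emph{Step 2: $\mathcal U(e_2)\subset\Gamma$.} By (M2) and \eqref{eq:e2}, $\Gamma$ contains all $\rho(e_1,re_2,0)$. Let $b\in\mathcal T_1$ be orthogonal to $e_2$. Applying these elements to $b$ gives $b+Re_2\subset\mathcal T$. Hence
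\begin{equation}\label{eq:step2}
\rho(e_2,rb,0)\in\Gamma\quad\text{for all $r\in R$ and $b\in\mathcal T_1\cap e_2^\perp$.}
\end{equation}
By symmetry, $\rho(e_1,rf_2,0)\in\Gamma$. For any $b\in\mathcal T_1$, a suitable such element sends $b$ to a vector of $\mathcal T_1\cap e_2^\perp$ which is congruent to $b-\pair b{e_2}f_2$ modulo $Re_1$. By Step 1, $\mathcal T_1\cap e_2^\perp$ and $e_1$ therefore generate $V\cap e_2^\perp$. Moreover, the $t_{re_2}$ topologically generate $\rho(e_2,0,\Lambda)$. The claim follows from \eqref{eq:e1} and \eqref{eq:step2}.

\emph{Step 3: the case $\pair Va=R$.} We have $t_{e_2}t_{f_2}(e_2)=-f_2$. An isotropic $b\in V$ with $\pair b{e_2}=1$ has the form $f_2+v+ce_2=\rho(e_2,v,c)f_2$, with $v$ orthogonal to $e_2$ and $f_2$. Thus $Rb\in\Gamma\cdot Re_2$ whenever $b\in V$ is isotropic and $\pair b{e_2}$ is a unit. By Step 1, some such $b$ pairs with $a$ to a unit. Moving $Rb$ to $Re_2$ and repeating the argument gives $Ra\in\Gamma\cdot Re_2$. We conclude by Step 2.

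\emph{Step 4: the second case.} Let $Re\oplus Rf$ be one of the two planes. Step 3 applies to $e$ and to $a+e$. So \eqref{eq:e2} shows that $\rho(a,v,c)\in\Gamma$ if $v\in V\cap a^\perp$ is orthogonal to this plane. Every element of $V\cap a^\perp$ is a sum of two vectors of this kind, one for each plane.
\end{proof}

A matrix $B\in M_r(R)$ \emph{represents} a tuple $x\in H^r$ if $\pair{x_i}{x_j}=B_{ij}-\ov{B_{ji}}$ and $B_{ii}$ lifts $\mu(x_i)$. Two tuples are \emph{isometric} if one matrix represents both. A tuple $y$ is \emph{dual} to $x$ if $\pair{x_i}{y_j}=\delta_{ij}$.

\begin{prop}\label{prop:witt}
Assume that $V$ has reduced rank $\geq8r+4$. Let $x\in H^r$ admit a dual tuple and satisfy $\pair{x_i}{x_j}\in\m$ and $\pair{x_i}V\subset I$. If $x'\in x+(IV)^r$ is isometric to $x$, then $x'\in\Gamma x$.
\end{prop}
\begin{proof}
We first treat a special case. Suppose that $x$ has a totally isotropic dual tuple $y$, orthogonal to two mutually orthogonal hyperbolic planes in $V$, and that $x_i'-x_i\in I(V\cap y^\perp)$. By Proposition \ref{prop:eichler}, $\mathcal U(a)\subset\Gamma$ for all $a\in\sum Iy_j$.

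Let $\epsilon\in I$ and $v\in V\cap y^\perp$. The element $\rho(\ov\epsilon y_i,v,c)$ fixes $y$, and it sends $x_j$ to $x_j+\delta_{ij}\epsilon v$ modulo $I^2y_i$. The same holds for any tuple of $\Gamma x$ to which $y$ is dual. Composing such elements, we find $x''\in\Gamma x$ with
\[x''_i=x'_i+\sum_jb_{ij}y_j,\qquad b_{ij}\in I^2.\]
As $x''$ and $x'$ are isometric, $b_{ij}=\ov{b_{ji}}$ and $b_{ii}\in\Lambda\cap I$. The module $\Lambda\cap I$ is spanned by the elements $(g-1)(\ov g-1)$. So $(b_{ij})$ is a $\Z_\ell$-combination of matrices $(\ov{a_i}a_j)$ with all $a_i\in I$. For $a=\sum a_jy_j$, the element $t_a$ adds $\sum_j\ov{a_i}a_jy_j$ to $x_i'$. Hence $x''\in\Gamma x'$, which settles the special case.

In general, $x$ and a dual tuple span a free submodule $U$ of rank $2r$ on which the form is perfect. Thus $H=U\oplus U^\perp$. The image of $V\cap U^\perp$ in $V/IH$ is the kernel of the projection to $U/IU\cong\Z_\ell^{2r}$. So $V\cap U^\perp$ has reduced rank $\geq4r+4$, and it contains $2r+2$ mutually orthogonal hyperbolic planes $Re_j\oplus Rf_j$.

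Let $B$ represent the dual tuple. Adding $e_{r+i}-\sum_jB_{ij}f_{r+j}$ to its $i$-th member gives a totally isotropic dual tuple $y^0$. Put $y_i=y_i^0+f_i$, so that $V=(V\cap y^\perp)\oplus\bigoplus_{j\leq r}Re_j$. Write $x'-x=w'+w$ accordingly, with $w'_i\in I(V\cap y^\perp)$ and $w_i\in\sum_{j\le r} Ie_j$. The tuple $x+w$ is isometric to $x$, and it lies in $\Gamma x$ by the special case applied with $y^0$. Some basis of $\sum Ry_j$ is dual to $x+w$. The special case, applied with this basis, gives $x'\in\Gamma(x+w)$.
\end{proof}

\begin{lem}\label{lem:open}
Assume that the form on $V_\Q$ is non-degenerate. Let $\mathbf S$ be the $\Q_\ell$-group of isometries of $V_\Q$ with determinant $1$ over $R_\Q$, acting trivially on $V_\Q^\perp$. Then $\Gamma$ contains an open subgroup of $\mathbf S(\Q_\ell)$.
\end{lem}
\begin{proof}
Decomposing under the characters of $G$ shows that $\mathbf S$ is geometrically a product of symplectic and special linear groups. Take a hyperbolic plane $Re\oplus Rf\subset V$. The groups $\mathcal U(e),\mathcal U(f)\subset\Gamma$ are open in the unipotent radicals of two opposite parabolic subgroups, which are proper in each simple factor. Their Lie algebras generate that of $\mathbf S$.
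\end{proof}

\subsection{The homology of an abelian cover}\label{sub:cover}
Let $D\to C$ be a connected \'etale $G$-cover of smooth projective curves of genus $\geq2$, over an algebraically closed field of characteristic $\neq\ell$. Let $\pi$ be the pro-$\ell$ fundamental group of $C$. Shapiro's lemma and Poincar\'e duality identify
\[H:=H_1(D)=H_1(\pi,R)=H^1(\pi,R)(1).\]
Let $M$ be a free $R$-module of finite rank. Since $H_i(G,M)=0$ for $i>0$, the Hochschild--Serre spectral sequence gives
\[H_2(M\rtimes G)=H_2(G)\oplus(\wedge^2M)_G,\]
where the exterior square is taken over $\Z_\ell$. A class $x\in H^1(\pi,M)$ defines a homomorphism $\pi\to M\rtimes G$ up to conjugacy. Let $Q(x)\in(\wedge^2M)_G$ be the second component of the image of $[C]\in H_2(\pi)$.

The rule $a\otimes b\mapsto a\ov b$ gives $(\wedge^2R)_G=R/\Lambda$ and $(\wedge^2R^2)_G=R/\Lambda\oplus R\oplus R/\Lambda$. For $x,y\in H$, write
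\[Q(x,y)=(\mu(x),\pair xy,\mu(y)).\]
The functoriality of $Q$ in $M$ shows that $H$ is a quadratic module. For a tuple $x$, the element $Q(x)$ records its isometry class.

The cup product of the two tautological cocycles on $R^2\rtimes G$ vanishes on $H_2(G)$ and computes the middle component. Hence $\pair xy=\sum_g(x\cdot gy)g$, where the dot is the intersection form of $D$. The augmentation of $\pair xy$ is the intersection number of the images in $H_1(C)$.

The construction is natural in the pair $(\pi\to G,[C])$, and specialization of smooth proper curves preserves this pair. So in a family of such covers, the geometric monodromy acts by isometries.

\section{A linear system with large monodromy}\label{sec:monodromy}

A smooth curve, possibly disconnected, in a smooth projective variety of dimension $\geq3$ lies on a smooth hypersurface section. This is \cite[Theorem 7]{AK} over infinite fields and \cite[Theorem 1.1]{Poonen} over finite fields. By induction, it lies on a smooth complete intersection surface.

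\begin{prop}\label{prop:family}
Let $k$ be a finite field of characteristic $\neq\ell$. Let $\psi\colon Y'\to Y$ be an isogeny of abelian varieties over $k$ whose geometric kernel $G$ is an $\ell$-group. Let $z\in CH_1(Y)$ and $N\geq1$. After extending $k$ in degree prime to $\ell$, there exist a smooth projective surface $\Sigma$, a morphism $f\colon\Sigma\to Y$, a very ample line bundle $L$, and a smooth curve $C\in|L|$ of genus $\geq2$, with the following properties.
\begin{enumerate}
\item $f_*[C]\equiv z$ modulo $\ell^NCH_1(Y)$.
\item The curve $D=C\times_YY'$ is geometrically connected, and the map $H=H_1(D)\to T_\ell Y'$ is surjective. Its kernel $V$ contains $IH$ and has reduced rank $\geq N$. The form on $V_\Q$ is non-degenerate.
\item As $C$ varies over the smooth members of $|L|$, the geometric monodromy group $\Gamma$ of $H$ satisfies (M1) and (M2).
\end{enumerate}
\end{prop}
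\begin{proof}
Write $z=\sum n_iZ_i$, and embed the normalizations $Z_i'$ disjointly in $Y\times\P^d$, with $d\geq3$. Choose a smooth complete intersection surface $\Sigma_0$ containing them. Let $\Sigma$ be its blow-up at a rational point, with exceptional curve $E$. Put
\[L=\mathcal O_{\Sigma_0}\Bigl(\sum n_iZ_i'\Bigr)(m)\otimes\mathcal O_\Sigma(-2E),\]
where $m$ is a large multiple of $\ell^N$. Then $L$ and $L(-E)$ are very ample, and $H^0(L)$ maps onto $H^0(\mathcal O_E(2))$. Moreover $L$ separates $2$-jets at each point, and it separates $1$-jets at any two points not both on $E$. The rational point and a smooth $C\in|L|$ exist after an extension of degree prime to $\ell$. Property (1) is clear. From now on we work over $\ov k$.

(2) Put $\Sigma'=\Sigma\times_YY'$. By weak Lefschetz, $\Sigma'$ and $D$ are connected, $H_1(\Sigma')=T_\ell Y'$, and $H$ maps onto this group. As $G$ acts trivially on $T_\ell Y'$, we have $IH\subset V$.

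The image of $V$ in $H_1(C)$ is $K=\ker(H_1(C)\to T_\ell Y)$. So the reduced rank of $V$ is at least $2g(C)-4\dim Y$, which tends to infinity with $m$. The space $V_\Q$ is the orthogonal sum of $IH_\Q$ and $K_\Q$. The latter is the rational Tate module of an abelian subvariety of $J(C)$, so the form is non-degenerate.

(3) We use Picard--Lefschetz theory \cite[Exp.~XV, XVII, XVIII]{SGA7}. By the jet conditions, the members of $|L|$ with a non-nodal singularity or with several singular points have codimension $\geq2$. So a general pencil is a Lefschetz pencil. Above each node lie $|G|$ nodes, with vanishing cycles $\pm g\delta$, and the local monodromy is topologically generated by $t_\delta$. Let $\Delta$ be the set of $\Gamma$-conjugates of these vanishing cycles. The $t_\delta$, for $\delta\in\Delta$, topologically generate $\Gamma$.

We have $\Delta\subset V$. A class in $H^1(D,\Z/\ell^j)$ which vanishes on $\Delta$ extends to a global section of the first direct image sheaf of the pencil on $\Sigma'$. This pencil has a section, so the Leray spectral sequence shows that the class comes from $\Sigma'$. Hence $\Delta$ generates $V$.

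Consider a nodal member of $|L|$, together with lifts to $\Sigma'$ of $j$ distinct nodes. These data determine a $\Gamma$-orbit of tuples $(\pm\delta_1,\dots,\pm\delta_j)$. The orbit is constant in irreducible families, because the vanishing cycle of a node is compatible with generization. For $j=1$, the data form an open subset of a projective bundle over $\Sigma'$. For $j=2$ and nodes not both on $E$, they form an open subset of a projective bundle over an open subset of $\Sigma'\times\Sigma'$. Both families are irreducible. In particular, $\Delta$ is one orbit up to sign.

Now take $C_0=E+C'$, where $C'\in|L(-E)|$ is smooth and meets $E$ transversally, in three points. The cover splits over $E$. With suitable signs, the vanishing cycles at the three nodes on one lift of $E$ satisfy
\[\delta_1+\delta_2+\delta_3=0,\qquad\pair{\delta_i}{\delta_j}=0.\]
The images of $\delta_1,\delta_2$ in $H^1(C,\F_\ell)$ form a basis of the kernel of $H^1(C_0,\F_\ell)\to H^1(C',\F_\ell)$. The annihilator of $K$ is $H^1(Y,\F_\ell)$. It meets this kernel trivially, as $C'$ is ample. By Nakayama's lemma, pairing with $(\delta_1,\delta_2)$ maps $V$ onto $R^2$.

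In particular, for each $\delta\in\Delta$ there is $h$ with $\pair h\delta=1$. The equality $\mu(t_\delta h)=\mu(h)$ then gives $\mu(\delta)=0$. This completes (M1).

Each $t_{\delta_i}$ lies in $\Gamma$, so \eqref{eq:e2} gives $\rho(\delta_i,\delta_j,0)\in\Gamma$ for $i\neq j$. The three nodes impose independent conditions on $L$. We can therefore smooth one of them and keep the other two. The two nodes of the new curve are not both on $E$: otherwise the curve would contain $E$, as $L\cdot E=2$, and would have three nodes. Thus $(\delta_i,\delta_j)$ and $(\delta_i,g\delta_j)$ arise from the same irreducible family, and they are conjugate up to signs.

It follows that $\rho(\delta_i,r\delta_j,0)\in\Gamma$ for all $r\in R$ and $i\neq j$. The relation $\sum\delta_j=0$ then gives $\rho(\delta_i,r\delta_i,0)=\rho(\delta_i,0,r+\ov r)\in\Gamma$. Hence $t_{r\delta_i}\in\Gamma$, and by \eqref{eq:e2} the pair $\delta_1,\delta_2$ satisfies (M2).
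\end{proof}

\section{Frobenius-invariant lifts}\label{sec:lifts}

Let $X$ be an abelian variety over $k=\F_q$, let $T=T_\ell X$, and let $r=2\dim X$. We apply Proposition \ref{prop:family} to
\begin{equation}\label{eq:psi}
\psi=(1,\ell^n)\colon Y'=X\times X\to Y=X\times X,\qquad G=X[\ell^n](\ov k),
\end{equation}
and we keep its notation. We still write $k=\F_q$ for the extended field. Let $\mathcal G\subset GL(H)\times\operatorname{Gal}(\ov k/k)$ be the arithmetic monodromy group. It contains $\Gamma$ and the Frobenius $F$ of $D$, and it acts $R$-semilinearly on $H$.

Let $\pi$ be the pro-$\ell$ fundamental group of $C_{\ov k}$, and let $\varphi\colon\pi\to T$ be induced by the first projection $Y\to X$. A \emph{lift} is a class
\[s\in H^1(\pi,T\otimes R)=T\otimes H(-1)\]
whose augmentation is $\varphi$. It is \emph{flat} if $Q(s)$ comes from $\wedge^2T$, via $T=T\otimes1\subset T\otimes R$. In that case, applying the augmentation shows that $Q(s)$ is the image of $\varphi_*[C]\in\wedge^2T$. The group $\mathcal G$ acts on lifts and preserves flatness.

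In a basis of $T$, a lift is a tuple $x\in H^r$, and the augmentation of $\pair{x_i}h$ is $\pm\varphi_i(h)$. So $x$ admits a dual tuple, and $\pair{x_i}V\subset I$. Any two flat lifts are isometric.

\begin{prop}\label{prop:lift}
Assume that the class of $f_*[C]$ lies in $\psi_*\HH(Y')$, that $\varphi_*[C]\in\ell\wedge^2T$, and that $V$ has reduced rank $\geq8r+4$. Then some $\gamma\in\Gamma F$ fixes a flat lift.
\end{prop}
\begin{proof}
By Proposition \ref{prop:witt}, it suffices to find a flat lift $s$ with $Fs-s\in T\otimes IV$.

Put $T_Y=T\oplus T$ and $T_{Y'}=T\oplus\ell^nT\subset T_Y$. Let $\Pi=(T\otimes R)\rtimes T$, where the second factor acts through $G$. With $A=T\otimes I$, the augmentation gives an extension
\[1\to A\to\Pi\to T_Y\to1.\]
Over $T_{Y'}$ it is split by $j(a,b)=(a\otimes1,b)$. Each homomorphism $\sigma\colon\pi\to\Pi$ over $T_Y$ defines a lift $s_\sigma$. The obstruction to the existence of $\sigma$ lies in $H^2(\pi,A)=A_G$, and it is the cap product of the extension class with $f_*[C]$. It vanishes because $f_*[C]$ comes from $H_2(T_{Y'})$. So the $\sigma$ form a torsor under $Z^1(\pi,A)$.

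\emph{Step 1: an equivariant invariant of $\sigma$.} Lift $F$ to the arithmetic fundamental group of $D$. It then acts compatibly on $\pi$, $T_{Y'}$, $T_Y$ and $\Pi$. Let $C_\bullet(-)$ be the completed normalized bar complex, on which we let $F$ act by $q^{-1}F_*$.

The $\ell$-primary cohomology of $C$, $Y'$ and $Y$ is that of their fundamental groups. So $\HH(Y)$ is the group of pairs
\[(c,b)\in C_2(T_Y)\oplus C_3(T_Y),\qquad\partial c=0,\quad\partial b=(F-1)c,\]
modulo the pairs $(\partial w,(F-1)w+\partial w')$. The same description applies to $C$ and $Y'$.

Represent $[C]\in\HH(C)$ by a pair $(c,b)$ for $\pi$. Represent a preimage of $f_*[C]$ in $\HH(Y')$ by a pair for $T_{Y'}$, and let $(c',b')$ be its image under $j$. The map $C_\bullet(\Pi)\to C_\bullet(T_Y)$ is surjective; let $N_\bullet$ be its kernel. After modifying $(c',b')$ within its class, we may assume that $(c,b)$ and $(c',b')$ have the same image in $C_\bullet(T_Y)$. Define
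\[d(\sigma)=[\sigma_*c-c']\in H_2(N_\bullet).\]
Write ${}^F\!\sigma=F\sigma F^{-1}$. We have
\[F(\sigma_*c-c')={}^F\!\sigma_*c-c'+\partial({}^F\!\sigma_*b-b'),\qquad{}^F\!\sigma_*b-b'\in N_3.\]
Hence $Fd(\sigma)=d({}^F\!\sigma)$.

\emph{Step 2: the choice of $\sigma$.} The Hochschild--Serre spectral sequence converging to $H_*(N_\bullet)$ has terms $H_i(T_Y,\wedge^mA)$ with $m\geq1$. It gives an exact sequence
\[\wedge^2A\to H_2(N_\bullet)\xrightarrow{\ \lambda\ }H_1(T_Y,A)\to0,\]
and $\ker\lambda$ is $F$-stable. The edge map $\lambda$ is the cap product with the cochain $\kappa\colon\Pi\to A$ given by the projection $T\otimes R=T\oplus A\to A$. Indeed, $\kappa$ restricts to the identity on $A$, and its coboundary comes from $T_Y$. For $w\in Z^1(\pi,A)$ we have $\kappa\circ(w\sigma)-\kappa\circ\sigma=w$. Therefore
\begin{equation}\label{eq:twist}
\lambda d(w\sigma)-\lambda d(\sigma)=\pm f_*(w\cap[C]).
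\end{equation}
The composite $H^1(\pi,A)\cong H_1(\pi,A)\to H_1(T_Y,A)$ is surjective, since $\pi\to T_Y$ is. We may thus choose $\sigma$ with $\lambda d(\sigma)=0$.

\emph{Step 3: $Fs_\sigma-s_\sigma\in T\otimes IV$.} Write ${}^F\!\sigma=w\sigma$. By Step 1 and \eqref{eq:twist}, the class $w\cap[C]$ dies in $H_1(T_Y,A)$. So it comes from $H_1(\pi_0,A)=H_1(\pi_0)\otimes T\otimes I$, where $\pi_0=\ker(\pi\to T_Y)$. The map $H_1(\pi_0)\otimes R\to H_1(\pi,R)=H$ is $R$-linear and has image in $V$. The claim follows.

\emph{Step 4: flatness.} The class $d(\sigma)$ comes from $\wedge^2A$. So $\sigma_*[C]\in H_2(\Pi)$ is the sum of a class in $j_*H_2(T_{Y'})$ and a class coming from $\wedge^2A$. Let $x$ be the tuple corresponding to $s_\sigma$. Projecting to $(T\otimes R)\rtimes G$, we see that $x$ is represented by $B_0+B_1$, with $B_0\in M_r(\Z_\ell)$ and $B_1\in M_r(I^2)$.

Let $y$ be dual to $x$ and represented by $B_2$. For $P\in M_r(I^2)$, the tuple $x+Py$ is represented by
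\[B_0+B_1-P+PB_2\ov P^{\,t}.\]
The equation $P=B_1+PB_2\ov P^{\,t}$ can be solved in $M_r(I^2)$ by iteration. Then $s=x+Py$ is a flat lift. Since $I^2H\subset IV$, it still satisfies the conclusion of Step 3.
\end{proof}

\section{From a product of Jacobians to one Jacobian}\label{sec:one}

We first recall how $1$-cycles produce factorizations; compare \cite[Proposition 2.1]{Voisin} and \cite[Proposition 3.4]{SS}.

\begin{lem}\label{lem:hom}
Let $X$ be an abelian variety over a field $k$ and let $z\in CH_1(X)$. There is a homomorphism $h_z\colon\widehat X\to X$ which factors through a product of Jacobians of curves with a $k$-point, and whose action on $\ell$-adic Tate modules is the class of $z$ in $\wedge^2T_\ell X(-1)\subset\operatorname{Hom}(T_\ell\widehat X,T_\ell X)$.
\end{lem}
\begin{proof}
By \cite[Proposition 3.2]{SS}, we can write $z=\sum n_if_{i*}[C_i]$, where the $C_i$ are smooth projective geometrically integral curves with a $k$-point. Up to a universal sign, $h_z=\sum n_if_{i*}f_i^*$.
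\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
By assumption, there are pointed curves $C_j$ and morphisms $a_j\colon C_j\to X$ and $b_j\colon C_j\to\widehat X$ with $\sum a_{j*}b_j^*=n$. Embed the $C_j$ disjointly in $X\times\widehat X\times\widehat X\times\P^d$, with first three coordinates $(a_j,b_j,0)$. Choose a smooth complete intersection surface $\Sigma$ containing them.

For all large $m$, the system $|\mathcal O_\Sigma(\sum C_j)(m)|$ has a smooth member $C$ through a given $k$-point of $\Sigma$. This is Bertini's theorem if $k$ is infinite, and \cite[Theorem 3.1 and Example 4.3]{EW} if $k$ is finite. The curve $C$ is ample, hence geometrically connected.

Let $f_1,f_2,f_3$ be the first three projections, restricted to $C$. The homomorphisms $f_{i*}f_j^*$ depend additively on the class of the curve. Let $h_{ij}$ be their values on a hyperplane section of $\Sigma$. By weak Lefschetz, an ample curve on $\Sigma$ generates the third factor, so $h_{33}$ is an isogeny. Fix an integer $e$ and an isogeny $\lambda\colon\widehat X\to X$ such that $b=\lambda(h_{32}+eh_{33})$ is an isogeny. Put $a=h_{12}+eh_{13}$. These choices do not depend on $m$, and we take $m$ divisible by $n\deg b$.

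Let $v=f_2^*+ef_3^*\colon X\to J(C)$. The left ideal $\operatorname{Hom}(J(C),X)\circ v$ of $\operatorname{End}(X)$ contains
\[f_{1*}v=n+ma\qquad\text{and}\qquad\lambda f_{3*}v=mb.\]
So it contains $m\deg b$, and hence $m^2/n$. It also contains $(1-\frac mna)(n+ma)=n-\frac{m^2}na^2$. Thus it contains $n$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{prop}\label{prop:ell}
Let $X_0$ be an abelian variety over a finite field $k$, and let $\ell$ be invertible in $k$. Then $X_0$ is a prime-to-$\ell$ direct summand of a product of Jacobians of curves with a $k$-point.
\end{prop}
\begin{proof}
Put $X=X_0\times\widehat X_0$ and $T=T_\ell X=T_1\oplus T_2$. Let $\tau\in\wedge^2T(-1)$ be the image of the identity in $\operatorname{End}(T_1)=T_1\otimes T_2(-1)$. It is $F$-invariant. It defines a perfect alternating form on $T^*$, for which $T_1^*$ and $T_2^*$ are Lagrangian.

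It suffices to find a $1$-cycle on $X$ whose class is congruent to a unit multiple of $\tau$ modulo $\ell$. Indeed, Lemma \ref{lem:hom} then gives an isogeny $\widehat X\to X$ of degree prime to $\ell$ which factors as required. The cycle may have coefficients in $\Z_\ell$. By taking norms, it may also be defined over an extension of degree prime to $\ell$.

\emph{Step 1: the family of curves.} Lift $\tau$ to $\tilde\tau\in\HH(X)$. For an integer $m$, let $i_m\colon X\to X\times X$ be the map $x\mapsto(x,mx)$. With $\psi$ as in \eqref{eq:psi}, put
\[\zeta_n=(i_{\ell^n})_*\tilde\tau+(\ell^n-1)(i_0)_*\tilde\tau=\psi_*\bigl((i_1)_*\tilde\tau+(\ell^n-1)(i_0)_*\tilde\tau\bigr)\in\HH(Y).\]
Each class in $H^3(Y,\Q_\ell/\Z_\ell(1))$ is inflated from some quotient $(T_Y/\ell^c)\rtimes\widehat\Z$ of the fundamental group. Its pullbacks under $i_{\ell^n}$ and $i_0$ agree for $n\geq c$. Hence $\zeta_n\to0$. The image of $CH_1(Y)\otimes\Z_\ell$ is open in $\HH(Y)$, by Tate's theorem \cite{Tate} and hard Lefschetz. So we may fix $n\geq1$ such that $\zeta_n$ is algebraic.

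Choose $N\geq\max(n+3,8r+4)$ with $\deg\psi\mid\ell^N$, and choose $z\in CH_1(Y)$ with class $\equiv\zeta_n\bmod\ell^N$. Apply Proposition \ref{prop:family}. The class of $f_*[C]$ lies in $\psi_*\HH(Y')$. View its geometric class as a block matrix $(\vartheta_{ij})\colon T^*\oplus T^*\to T\oplus T$. Then
\begin{equation}\label{eq:blocks}
\vartheta_{11}\equiv\vartheta_{21}\equiv\ell^n\tau\pmod{\ell^N}.
\end{equation}
By Proposition \ref{prop:lift}, some $\gamma\in\Gamma F$ fixes a flat lift, which we regard as a map $s\colon T^*\to H(-1)$. Let $\beta\colon D\to Y'\to X$ be the second projection, and put $\omega=\ell^{-n}\vartheta_{11}$. The image of $s$ in $H_1(C)$ is Poincar\'e dual to $\varphi$. Together with flatness, this gives
\begin{equation}\label{eq:s}
\pair{s(a)}{s(b)}=\pm\ell^n\omega(a,b),\qquad\beta_*\circ s=\pm\ell^{-n}\vartheta_{21}\equiv\pm\tau\pmod\ell.
\end{equation}

\emph{Step 2: a $\gamma$-invariant class.} By \eqref{eq:blocks}, we have $\omega(a,b)=\tau(a,\eta b)$ with $\eta\equiv1\bmod\ell^3$. The operator $\eta$ is self-adjoint for $\tau$ and commutes with $F$. The binomial series defines $\eta^{-1/2}\equiv1\bmod\ell$. The modules $W_i=\eta^{-1/2}T_i^*$ are complementary $F$-stable Lagrangians for $\omega$. Choose $\omega$-dual bases $(a_i)$ of $W_1$ and $(b_i)$ of $W_2$. Then $\gamma$ fixes
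\[u=\sum_is(a_i)\otimes s(b_i)\in M:=(H\otimes_{\Z_\ell}H)_G(-1).\]

Let $Z=(D\times D)/G$, for the diagonal action. This is a smooth projective surface, and $(x,y)\mapsto\beta(x)-\beta(y)$ defines a morphism $Z\to X$. The composite
\begin{equation}\label{eq:push}
M\to H_2(Z)(-1)\to H_2(X)(-1)
\end{equation}
sends $x\otimes y$ to $-\beta_*x\wedge\beta_*y$. By \eqref{eq:s}, it sends $u$ to $\pm\tau$ modulo $\ell$.

\emph{Step 3: an open set of elements with an invariant class.} Let $U_i=R_\Q\,s(W_i)$ and $U_i'=IU_i\subset V_\Q$, for $i=1,2$. The $G$-invariant part of $U_i$ lies in $V_\Q^\perp$. By \eqref{eq:s}, the spaces $U_1'$ and $U_2'$ are totally isotropic and dual to each other. So there is a $\gamma$-stable decomposition
\[V_\Q=U_1'\oplus U_2'\oplus U_3',\qquad U_3'=V_\Q\cap(U_1'\oplus U_2')^\perp.\]
Identify $M_\Q$ with $\operatorname{End}_R(H_\Q)$ by $x\otimes y\mapsto\pair{-}yx$. Then $u$ becomes $\pm\ell^n$ times the projector onto $U_1$ along $U_2\oplus(U_1\oplus U_2)^\perp$. That is,
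\[u=\pm\ell^n(P_0+P_1),\]
where $P_0$ is a projector of $V_\Q^\perp$, and $P_1$ is the projector of $V_\Q$ onto $U_1'$. The group $\mathcal G$ acts on $V_\Q^\perp\cong(T_\ell Y')_\Q$ through $\operatorname{Gal}(\ov k/k)$, which the image of $\gamma$ generates topologically. So all of $\mathcal G$ fixes $P_0$.

Choose $c\geq1$ such that $\ell^cM$ is torsion-free. Let $\Omega\subset\mathcal G$ be the open neighbourhood of $\gamma$ consisting of the elements which fix $u$ modulo $\ell^cM$ and have degree $\equiv1\bmod\ell$. Let $\nu$ be the order of $F$ acting on $G$. The $\nu$-th power of any element of $\mathcal G$ is $R$-linear.

For $t\in\Z_\ell^\times$, let $g_t$ act by $t$ on $U_1'$, by $t^{-1}$ on $U_2'$, and trivially on $U_3'\oplus V_\Q^\perp$. It commutes with $\gamma$. By Lemma \ref{lem:open}, it lies in $\Gamma$ for $t$ close to $1$. We can therefore choose $t$ so that $\gamma_1=g_t\gamma$ lies in $\Omega$, and $\gamma_1^\nu$ has no common eigenvalue on $U_1'$ and on $U_2'\oplus U_3'$.

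A factorization of a polynomial into two coprime monic factors persists under small perturbations. So for $\gamma'\in\Omega$ close to $\gamma_1$, there is a projector $P_1'$ of $V_\Q$ which is a polynomial in $(\gamma')^\nu$ and tends to $P_1$ as $\gamma'\to\gamma_1$. It is $R$-linear and commutes with $\gamma'$. For $\gamma'$ close enough, $\pm\ell^n(P_0+P_1')$ is the image of an element $u'\in u+\ell^cM$. Now $\gamma'u'-u'$ is torsion and lies in $\ell^cM$. Hence $\gamma'u'=u'$.

\emph{Step 4: algebraicity.} By Chebotarev's theorem, we may take $\gamma'$ to be a Frobenius element at a closed point $b$ of $|L|$ which corresponds to a smooth curve. The degree of $b$ is prime to $\ell$. Parallel transport of $u'$ gives a Galois-invariant class in $H_2(Z_b)(-1)$, where $Z_b=(D_b\times D_b)/G$.

The Tate conjecture for divisors holds for $D_b\times D_b$ by \cite{Tate}, and hence for its finite quotient $Z_b$. It holds integrally, because the cokernel of $\operatorname{Pic}(Z_b)\otimes\Z_\ell\to\HH(Z_b)$ is the torsion-free group $T_\ell\operatorname{Br}(Z_b)$. So our class is algebraic over $k(b)$. By \eqref{eq:push}, its pushforward to $X$ is $\pm\tau$ modulo $\ell$.
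\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The integers $n$ such that $n_X$ factors through a product of Jacobians of pointed curves form an ideal $\mathfrak a\subset\Z$. By Proposition \ref{prop:ell}, it contains a power of $p$. On $X\times\widehat X$, the $1$-cycle $c_1(\mathcal P)^{2g-1}$ has class $\pm(2g-1)!\,\tau$. So $(2g-1)!\in\mathfrak a$ by Lemma \ref{lem:hom}, and hence $p^e\in\mathfrak a$. Part (a) now follows from Theorems \ref{thm:one} and \ref{thm:SS}.

For (b), it remains to show that $\mathfrak a$ contains an integer prime to $p$. In case (ii), $\theta$ is the class of a line bundle on $X$ by Lang's theorem, and $(g-1)!$ is prime to $p$. So Theorem \ref{thm:SS} applies with $S=\{p\}$. Case (i) is a special case of (iii).

In case (iii), put $W=W(\ov k)$. Hensel's lemma gives orthogonal idempotents $e_i\in\operatorname{End}(X)\otimes W$, with sum $1$, whose ranks $r_i$ on $H^1(X_{\ov k}/W)$ are less than $p$. The map $a\mapsto(a\times1)^*c_1(\mathcal P)$ is additive, so $c_1(\mathcal P)=\sum\xi_i$ with $\xi_i\in\operatorname{NS}(X\times\widehat X)\otimes W$. The crystalline class of $\xi_i$ lies in $e_iH^1(X)\otimes H^1(\widehat X)$, and so its $(r_i+1)$-th power vanishes. In cohomology,
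\[\operatorname{ch}(\mathcal P)=\prod_i\sum_{j\leq r_i}\xi_i^j/j!.\]
Thus $c_1(\mathcal P)^{2g-1}/(2g-1)!$ is numerically equivalent to a cycle over $k$ with coefficients in $W$. Since $W\cap\Q=\Z_{(p)}$, the coefficients may be taken in $\Z_{(p)}$. Numerical and homological equivalence agree for $1$-cycles on abelian varieties. So some cycle has class $m\tau$ with $p\nmid m$, and $m\in\mathfrak a$ by Lemma \ref{lem:hom}.
\end{proof}

\section{Infinite ground fields}\label{sec:fg}

Let $G$ be a cyclic $\ell$-group. We call a collection of $\Z_\ell[G]$-lattices \emph{bounded} if the indecomposable summands of its members have bounded rank. These summands then fall into finitely many isomorphism classes, by the Jordan--Zassenhaus theorem. We use the Krull--Schmidt theorem freely. Duals, inflation and induction preserve boundedness.

\begin{lem}\label{lem:bounded}
Fix $d\geq1$. Each of the following operations on a lattice $L$ takes bounded collections to bounded collections:
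\begin{enumerate}
\item adjoining $d$ elements of $L_\Q$;
\item dividing by a saturated submodule generated by $d$ elements;
\item taking the kernel of a homomorphism $L\to\Z_\ell[G]$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $L=\bigoplus N\otimes\Z_\ell^{m_N}$, with $N$ in a fixed finite set. Any $d$ elements of $L_\Q$ involve only a saturated sublattice of $\Z_\ell^{m_N}$ of rank $\leq d\operatorname{rk}N$. Dually, a homomorphism to $\Z_\ell[G]$ vanishes on $N\otimes L_N$ for a saturated $L_N\subset\Z_\ell^{m_N}$ of corank $\leq\operatorname{rk}N$. So each operation only alters a direct summand of $L$ of bounded rank.
\end{proof}

\begin{prop}\label{prop:bounded}
Let $K$ be a complete discretely valued field whose residue field is algebraically closed of characteristic $\neq\ell$. Let $G$ be a cyclic quotient of $\operatorname{Gal}(K_s/K)$ of $\ell$-power order. The $\Z_\ell[G]$-lattices which are Galois-equivariant direct summands of $H^1(J_{\ov K},\Z_\ell)$, for some product of Jacobians $J$ over $K$, form a bounded collection.
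\end{prop}
\begin{proof}
Let $M$ be such a lattice, which we may assume indecomposable. Choose a finite Galois extension $K'/K$ over which the curves have semistable reduction, and whose group $\widetilde G$ maps onto $G$. Let $G_0$ be the kernel of $\widetilde G\to G$. The group $\widetilde G$ acts on the normalization $Z$ of the special fibres of the minimal regular models over $K'$.

Write $H=H^1(J_{\ov K},\Z_\ell)$. Then $H^1(Z,\Z_\ell)$ is the quotient of the $\operatorname{Gal}(K_s/K')$-invariants of $H$ by the saturation of $\sum(\sigma-1)H$, where $\sigma$ runs over $\operatorname{Gal}(K_s/K')$. This construction is additive and does not change $M$. So $M$ is a summand of $H^1(Z,\Z_\ell)$, and hence of $H^1(Z,\Z_\ell)^{G_0}$. We may assume that $\widetilde G$ permutes the components of $Z$ transitively. Then $Z/G_0$ has at most $|G|$ components.

Let $Z_1$ be a component of $Z$, with stabilizer $G_1$ in $G_0$. The Hochschild--Serre sequence for $[Z_1/G_1]$ gives
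\[0\to H^1(Z_1/G_1,\Z_\ell)\to H^1(Z_1,\Z_\ell)^{G_1}\to\operatorname{Hom}(G_1,\Q_\ell/\Z_\ell).\]
Here we use that homomorphisms to $\Z_\ell$ vanish on the finite stabilizers of points. The last group is cyclic, because $G_1$ is an extension of a cyclic group by a group of order prime to $\ell$. So $H^1(Z,\Z_\ell)^{G_0}$ arises from $H^1(Z/G_0,\Z_\ell)$ by adjoining at most $|G|$ elements.

By Lemma \ref{lem:bounded}, it remains to bound the lattices $H_1(B)$, where $B$ is a connected smooth projective curve with a faithful action of a subquotient $G'$ of $G$. The cover $B\to B/G'$ is tame. Put $R'=\Z_\ell[G']$. The standard presentation of the pro-$\ell$ fundamental group of a punctured curve shows that $H_1(B)$ is the middle homology of a complex
\[R'\to(R')^{2h}\oplus\bigoplus_jR'/N_jR'\to R'.\]
Here $h$ is the genus of $B/G'$, and $N_j$ is the sum of the elements of the inertia group at the $j$-th branch point. The middle terms form a bounded collection, and we conclude by Lemma \ref{lem:bounded}.
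\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fg}]
If $k$ is finite, (2) and (3) hold by Theorem \ref{thm:main}. Suppose that $k$ is infinite. It has a discrete valuation of residue characteristic $\neq\ell$; let $\varpi$ be a uniformizer. Embed $k$ in a field $K$ as in Proposition \ref{prop:bounded}, with the same uniformizer. Put $k_1=k(\mu_{\ell^3})\subset K$ and $G=\operatorname{Gal}(k_1(\varpi^{1/\ell^3})/k_1)$. This is a cyclic quotient of $\operatorname{Gal}(K_s/K)$ of order $\ell^3$.

By Heller--Reiner \cite{HR}, there are infinitely many indecomposable $\Z_\ell[G]$-lattices. Choose one, $M$, whose dual is not in the collection of Proposition \ref{prop:bounded}. The cyclotomic polynomials of $\ell$-power order are irreducible over $\Q_\ell$, so $M=M_0\otimes\Z_\ell$ for a $\Z[G]$-lattice $M_0$.

Let $E/k$ be an elliptic curve with good reduction at the valuation. Let $X_1$ be the twist of $E_{k_1}^{\operatorname{rk}M}$ by $M_0$, and put $X_2=\operatorname{Res}_{k_1/k}X_1$. Over $K$, the dual of $M$ is a direct summand of the first cohomology of $X_2$. So $X_2$ is not a prime-to-$\ell$ direct summand of a product of Jacobians, and neither is $X=(X_2\times\widehat X_2)^4$.

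The variety $X$ is geometrically a power of $E$, and it has a principal polarization by Zarhin's trick. By Theorem \ref{thm:SS}, it fails the integral Tate conjecture for $1$-cycles at $\ell$.
\end{proof}

\end{document}
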